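\documentclass[12pt]{article}
\usepackage[a4paper, total={15cm, 21cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Prep}{\mathrm{PrePer}}
\newcommand{\Vreg}{V_{\mathrm{reg}}}
\DeclareMathOperator{\tr}{tr}

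\title{A uniform Tits alternative for polarized endomorphisms in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Beaumont \cite{Bea25} proved a uniform Tits alternative for endomorphisms of the projective line. We extend it to all projective varieties in characteristic zero. A semigroup generated by finitely many polarized endomorphisms either has polynomial growth, or contains a free semigroup on two words whose lengths are bounded in terms of the dimension and the Picard number. The generators need not share a polarization. When they do, the bound depends only on the dimension.
\end{abstract}

\section{Introduction}

Let $V$ be an irreducible projective variety of dimension $n\geq1$ over an algebraically closed field $\K$. Consider a finite set $F$ of endomorphisms of $V$ and the semigroup $\langle F\rangle$ that it generates. If this semigroup does not grow polynomially, must it contain a free semigroup of rank $2$, and how long are the words needed to generate one?\bigskip

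As in \cite{Bea25}, we call two elements \textit{independent} if they satisfy no non-trivial semigroup relation. The \textit{diameter of independence} $\Delta(F)$ is the least $m$ for which two words of length at most $m$ in $F$ are independent. For a finitely generated semigroup $S$, we write $\Delta(S)$ for the supremum of $\Delta(F)$ over its finite generating sets. Since
\[\lim_{m\to\infty}\frac1m\log\#(F\cup\dots\cup F^{m})\geq\frac{\log2}{\Delta(F)},\]
a bound on $\Delta(S)$ gives uniform exponential growth.

An endomorphism $f$ is \textit{semi-polarized} if $f^{*}L=dL$ for some ample class $L$ and some integer $d\geq1$, and \textit{polarized} if moreover $d\geq2$. The equality is taken in the group $N^{1}(V)$ of line bundles modulo numerical equivalence. Such a map is finite of degree $d^{n}$. Its set of points with finite orbit is denoted by $\Prep(f)$.\bigskip

Bell, Huang, Peng and Tucker \cite{BHPT24} proved the alternative, without a bound on lengths, for $\Ps^{1}_{\CC}$ and for finite endomorphisms of abelian varieties, and asked about other varieties. Beaumont \cite{Bea25} showed that two endomorphisms polarized by the same line bundle are independent as soon as their sets of preperiodic points differ. He deduced that a finitely generated semigroup $S$ of non-constant endomorphisms of $\Ps^{1}_{\CC}$, not all of degree $1$, has polynomial growth or satisfies $\Delta(S)\leq2$. More recently, Zhang \cite{Zha26} proved the alternative, and the converse of Beaumont's criterion, for regular polynomial endomorphisms of $\CC^{2}$.

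There are two obstacles to a uniform bound on a general variety. Beaumont's criterion is false without a common polarization (Remark \ref{rem1}). Also, maps with the same preperiodic points can be independent \cite[\S3]{BHPT24}, and heights do not detect this. Our main result deals with both. Let $r(F)$ be the least dimension of an $F$-invariant subspace of $N^{1}(V)_{\Q}$ containing an ample class. It is at most the Picard number of $V$, and it equals $1$ when the elements of $F$ share a polarization.

\begin{theorem}\label{main}
For all $n,r\geq1$ there is a constant $C(n,r)$ with the following property. Let $V$ be a projective variety of dimension $n$ in characteristic $0$. Let $F$ be a finite set of semi-polarized endomorphisms of $V$, at least one of them polarized, with $r(F)\leq r$. Then either $\langle F\rangle$ has polynomial growth, or $\Delta(F)\leq C(n,r)$.
\end{theorem}

The variety may be singular, and the constant does not depend on the degrees, the number of generators or the field of definition. Its dependence on $n$ cannot be removed, even for $r=1$ (Remark \ref{rem2}). The part of the proof concerning distinct preperiodic sets holds in every characteristic.

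\begin{theorem}\label{preper}
For every $r\geq1$ there is a constant $c(r)$ such that the following holds for every $\K$ and $V$. If $F$ is a finite set of semi-polarized endomorphisms with $r(F)\leq r$, and if $\langle F\rangle$ contains polarized elements $f,g$ with $\Prep(f)\neq\Prep(g)$, then $\Delta(F)\leq c(r)$. Moreover, $f^{j}$ and $g^{k}$ are independent for all large $j,k$.
\end{theorem}

On projective space we obtain the higher-dimensional form of \cite[Theorem 1.3]{Bea25}.

\begin{theorem}\label{proj}
Let $S$ be a finitely generated semigroup of non-constant endomorphisms of $\Ps^{n}$ in characteristic $0$, not of polynomial growth. Then $\Delta(S)<+\infty$, so $S$ has uniform exponential growth. If $S\not\subset\mathrm{PGL}_{n+1}$, then $\Delta(S)\leq C(n,1)$.
\end{theorem}

A ping-pong argument reduces Theorem \ref{main} to semigroups that preserve canonical heights and Green currents (Section \ref{sec-ping}). The local vector fields preserving these currents form a Lie algebra of dimension at most $n^{2}+2n$ (Section \ref{sec-sym}), whose monodromy is virtually nilpotent (Section \ref{sec-mon}). This gives a linear representation of the whole semigroup, of bounded dimension, to which uniform results on linear groups apply.

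\section{Contractions and linear groups}

\begin{proposition}[{\cite[Proposition 2.1]{Bea25}}]\label{contr}
Consider two injective contractions of a complete metric space, with ratios of sum at most $1$. If their fixed points differ, they are independent.
\end{proposition}

\begin{theorem}\label{linear}
Let $m\geq1$.
\begin{itemize}
\item[(i)] For each finitely generated field $K$ there is $c_{1}(m,K)$ such that $\Delta(F)\leq c_{1}(m,K)$ for every finite $F\subset\GL_{m}(K)$ generating a group that is not virtually nilpotent.
\item[(ii)] There is $c_{2}(m)$ such that $\Delta(F)\leq c_{2}(m)$ for every finite $F\subset\GL_{m}(\CC)$ generating a group that is not virtually solvable.
\end{itemize}
\end{theorem}

Part (i) is \cite[Theorem 2.3]{BG05}. Part (ii), a version of Breuillard's strong Tits alternative for positive words, is stated in the notes \cite[Theorem 1.1]{Gel08}. For completeness we derive it, along the lines of \cite{BG05}, from two results of Breuillard \cite[Corollary 1.9 and Lemma 2.1]{Bre11}. Here ``bounded'' and $O(1)$ refer to bounds depending only on $m$.
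\begin{itemize}
\item If $F$ is as in (ii), some positive word of bounded length has an eigenvalue of absolute value $\geq2$ in a complex embedding, or $>1$ for an ultrametric absolute value.
\item For a finite set $F$ of $m\times m$ matrices over a local field $k$ of characteristic $0$, put $E=\inf_{g\in\GL_{m}(\bar k)}\max_{s\in F}\|gsg^{-1}\|$. Then some word of length $1\leq l\leq m^{2}$ has spectral radius at least $(cE)^{l}$, where $c=c(m)>0$, and $c=1$ if $k$ is ultrametric.
\end{itemize}

\begin{proof}[Proof of (ii)]
We may add $1$ to $F$. The Zariski closure of the group generated by $F$ acts on the quotient $\mathfrak{s}\neq0$ of its Lie algebra by the radical. Its image contains $\mathrm{Aut}(\mathfrak{s})^{\circ}$, with bounded index. For each coset $i$, choose positive words $p_{i},q_{i}$ of bounded length representing $i$ and $i^{-1}$. By Schreier's lemma, the words $p_{i}sq_{is}$, $s\in F$, generate a Zariski dense subgroup of $\mathrm{Aut}(\mathfrak{s})^{\circ}$. Projecting to a simple factor and changing $m$, we may assume that $1\in F\subset\mathrm{SL}_{m}$ and that $\langle F\rangle$ is Zariski dense in a connected simple group $\GG$.

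By the first result, we can embed the entries of $F$ in a local field so that $E\geq2$ (archimedean case) or $E>1$ (ultrametric case). Replacing $F$ by a bounded power, or the absolute value by a power, we make $E$ as large as we need in terms of $m$. We allow finite extensions of the field, and conjugate so that the elements of $F$ have norm at most $2E$. Words of bounded length and their inverses then have norm at most $E^{O(1)}$.

By the second result, a word $a$ of bounded length has spectral radius at least $E^{1/2}$. As $\det a=1$, in some exterior power $a$ has a simple eigenvalue $\lambda$, with $|\lambda|>1$, that exceeds all others in absolute value by a factor $E^{1/2m}$. We work in this representation, of bounded dimension $D$. Let $v$ be a unit eigenvector for $\lambda$ and $\pi$ the spectral projector. Writing $\pi$ as a polynomial in $a$, and triangularizing $a(1-\pi)$, we get
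\begin{equation}\label{prox}
\|\pi\|\leq E^{O(1)},\qquad\|\lambda^{-l}a^{l}-\pi\|\leq E^{O(1)-l/3m}.
\end{equation}

Since $\GG$ has no non-trivial character, it does not fix $[v]$. Power maps of $\GG$ are dominant, so the condition $b^{D!}[v]=[v]$ defines a proper subvariety of $\GG$, by equations of bounded degree. Among polynomials of at most that degree, the subspaces vanishing on $F^{l}$ decrease with $l$, and they stabilize as soon as two consecutive ones agree. Hence some word $b$ of bounded length lies outside this subvariety. By the Cayley--Hamilton theorem, $1=\sum_{j=1}^{D}t_{j}b^{j}$ with $|t_{j}|\leq E^{O(1)}$. So $\|\pi b^{j}v\|\geq E^{-O(1)}$ for some $1\leq j\leq D$.

By (\ref{prox}), for a suitable bounded $l$, both $a^{l}$ and $a^{l}b^{j}$ map a closed ball of radius $E^{-O(1)}$ around $[v]$ into itself, with Lipschitz constant at most $1/2$. The first fixes $[v]$ and the second does not. Proposition \ref{contr} concludes.
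\end{proof}

\section{Ping-pong without a common polarization}\label{sec-ping}

Let $F$ be a finite set of semi-polarized endomorphisms and $S=\langle F\rangle$. Fix an invariant subspace $N\subset N^{1}(V)_{\R}$ of dimension at most $r$, defined over $\Q$ and containing an ample class. Lifting $S$ and pulling back $N$ to the normalization, we assume from now on that $V$ is normal.

Each $w\in S$ induces an automorphism $w^{*}$ of $N$ and of its ample cone. Let $G$ be the group generated by these automorphisms, and $\GG$ its Zariski closure. Put $d_{w}=(\deg w)^{1/n}$ and $\bar w=w^{*}/d_{w}$. An ample class $L$ defines a norm
\[\|\alpha\|_{L}=\inf\{t>0\;|\;tL\pm\alpha\text{ are ample}\},\]
and $\bar w$ is an isometry for it if $w$ is semi-polarized by $L$. In that case, averaging an ample class of $N$ under the closure of $\bar w^{\mathbb{Z}}$ gives a fixed ample class. The fixed subspace is rational, so we may take $L\in N$.

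\paragraph{Systems of heights.} Let $K\subset\K$ be an infinite finitely generated field of definition for our data. We use Weil heights on $V(\bar K)$ in positive characteristic and Moriwaki heights \cite{Mor00} in characteristic $0$; see \cite[\S3.2]{BHPT24}. They are additive and functorial up to bounded functions. An ample height $h_{L}$, which we normalize to be $\geq1$, has the Northcott property: only finitely many points have bounded height and bounded degree over $K$.

Let $\mathcal{B}$ be the Banach space of functions on $V(\bar K)$ that are $O(\sqrt{h_{L}})$, with norm $\sup|u|/(R+\sqrt{h_{L}})$. Changing $L$ or $R\geq0$ gives an equivalent norm. The height of a numerically trivial line bundle lies in $\mathcal{B}$. Indeed, a power of such a bundle is pulled back from $\mathrm{Pic}^{0}$ of the Albanese variety, where the claim is the Cauchy--Schwarz inequality for the N\'eron--Tate pairing. (This estimate is used in a similar way in \cite{KS16}.) Thus each $\alpha\in N$ determines a coset of $\mathcal{B}$.

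A \textit{system of heights} is a family $h=(h_{\alpha})_{\alpha\in N}$ of representatives of these cosets that is linear in $\alpha$. Such systems form an affine space over $\mathrm{Hom}(N,\mathcal{B})$, on which $S$ acts on the right, by injective maps:
\[(h\cdot w)_{\alpha}=w^{*}h_{(w^{*})^{-1}\alpha}.\]

\paragraph{Systems of currents.} Suppose $\K=\CC$. By a \textit{current} we mean a closed $(1,1)$-current with continuous local potentials. Precisely, it is a section of the sheaf of continuous real functions modulo real parts of holomorphic functions, and so it can be pulled back by any holomorphic map. The curvature of a continuous metric on a line bundle is a current, and numerically trivial bundles have flat metrics. Each $\alpha\in N$ therefore determines a coset of $dd^{c}C^{0}(V)\cong C^{0}(V)/\R$. We define \textit{systems of currents} $T=(T_{\alpha})_{\alpha\in N}$, and the action of $S$ on them, as above. For $M\in\GL(N)$ we write $T\circ M=(T_{M\alpha})_{\alpha}$. Thus $w$ fixes $T$ exactly when $w^{*}T=T\circ w^{*}$.

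\begin{lemma}\label{fixed}
Let $f\in S$ satisfy $f^{*}L=dL$, with $L\in N$ ample and $d\geq2$. For the norms defined by $L$ and any large $R$, the map $f$ contracts both spaces of systems with ratio $d^{-1/2}$. If $\hat h$ is its fixed system of heights, then
\[\Prep(f)\cap V(\bar K)=Z(\hat h):=\{x\;|\;\hat h_{\alpha}(x)=0\text{ for all }\alpha\}.\]
If all of $S$ fixes $\hat h$, then every point of $Z(\hat h)$ has a finite $S$-orbit.
\end{lemma}

\begin{proof}
We have $\|(f^{*})^{-1}\|_{L}=1/d$, and pullback is an isometry of $C^{0}(V)/\R$. Also $h_{L}\circ f=dh_{L}+O(\sqrt{h_{L}})$, so $\sqrt{h_{L}\circ f}\leq\sqrt{dh_{L}}+O(1)$. For large $R$, pullback therefore has norm at most $\sqrt d$ on $\mathcal{B}$. This proves the first claim.

If $w$ fixes $\hat h$, then $\hat h_{\alpha}\circ w=\hat h_{w^{*}\alpha}$, so $w$ preserves $Z(\hat h)$. Since $\hat h_{L}=h_{L}+O(\sqrt{h_{L}})$, this set has bounded height, and the Northcott property gives the finiteness of orbits. Conversely, the linear form $\alpha\mapsto\hat h_{\alpha}(f^{k}x)$ has $d^{k}$ times the norm of $\alpha\mapsto\hat h_{\alpha}(x)$. So it vanishes if $x$ is preperiodic.
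\end{proof}

\begin{proposition}\label{common}
There is a constant $c(r)$ with the following property. If $F$ contains a polarized element and $\Delta(F)>c(r)$, then $G$ is virtually nilpotent and $S$ fixes a system of heights. If $\K=\CC$, then $S$ also fixes a system of currents.
\end{proposition}

\begin{proof}
Let $q\geq2$ be a common multiple of the orders of all roots of unity of degree at most $r!$. Set $c(r)=\max(c_{1}(r,\Q),2q^{2})$. By Theorem \ref{linear}(i), $G$ is virtually nilpotent, so $\GG^{\circ}$ is nilpotent.

Let $u\in S$ be semi-polarized. Then $u^{*}$ is semisimple, and the eigenvalues of $(u^{*})^{q}$ generate a torsion-free group. Hence $(u^{*})^{q}$ lies in a torus of $\GG^{\circ}$, and is central in $\GG^{\circ}$. If $v\in S$ is also semi-polarized, $\bar u^{q}$ and $\bar v^{q}$ therefore generate a relatively compact group. By averaging, $u^{q}$ and $v^{q}$ share a polarization.

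Suppose now that $u,v$ are polarized words of length at most $2q$. By Lemma \ref{fixed}, $u^{q}$ and $v^{q}$ are contractions of ratio at most $1/2$ for a common metric. They are not independent, so they have the same fixed point by Proposition \ref{contr}. Thus, in either space of systems, all polarized words of length at most $2q$ have the same fixed point $s$.

Let $f,g\in F$, with $f$ polarized. The word $v=f^{q}g^{q}$ is polarized, say by $L$. The word $v'=gf^{q}g^{q-1}$ satisfies $v'g=gv$, so it is polarized by a multiple of $(g^{*})^{-1}L$. Both fix $s$, and
\[(s\cdot g)\cdot v=(s\cdot v')\cdot g=s\cdot g.\]
As $v$ has only one fixed point, $s\cdot g=s$.
\end{proof}

\section{Symmetries of the Green currents}\label{sec-sym}

In this section and the next, $\K=\CC$. We fix $f\in S$ with $f^{*}L=dL$, $d\geq2$, and its fixed system of currents $T$. We take $L\in N$ very ample, and measure lengths with the corresponding Fubini--Study form $\omega$. Our use of a Poincar\'e map to study symmetries follows Levin \cite{Lev90} and Dinh and Sibony \cite{DS02}. The first lemma is Ueda's argument for Fatou maps \cite{Ued98}.

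\begin{lemma}\label{normal}
A family of holomorphic maps $\psi$ from a complex manifold to $V$ is normal if the currents $\psi^{*}T_{L}$ have locally uniformly bounded potentials.
\end{lemma}

\begin{proof}
Write $T_{L}=\omega+dd^{c}g$ with $g$ continuous. On a ball, let $u$ be the given potential of $\psi^{*}T_{L}$, and lift $\psi$ to a map $\Psi$ into the punctured affine cone over $V$. The function $\log\|\Psi\|+g\circ\psi-u$ is pluriharmonic. Multiplying $\Psi$ by a unit makes it zero. Then $\|\Psi\|$ is uniformly bounded above and below, and Montel's theorem applies.
\end{proof}

\paragraph{The equilibrium measure.} On a resolution of $V$, the map $f$ has dynamical degrees $1,d,\dots,d^{n}$, so its topological degree is dominant. Its equilibrium measure $\mu$ gives no mass to pluripolar sets \cite{Gue05}, in particular to proper analytic subsets of small balls. Let $J\subset V$ be its support. We use the following results of Dinh, Nguy\^en and Truong \cite[Theorems 1.1, 1.2 and Proposition 3.1]{DNT15}.
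\begin{itemize}
\item[(a)] The repelling periodic points in $J\cap\Vreg$ are Zariski dense.
\item[(b)] For $p$ outside a countable union of proper subvarieties, the fibers $f^{-k}(p)$ equidistribute towards $\mu$.
\item[(c)] For $0<\nu<1$ there is a dense Zariski open set $U_{\nu}\subset\Vreg$ such that each $a\in U_{\nu}$ is the center of a ball $B_{a}\subset U_{\nu}$ on which every $f^{k}$ has at least $(1-\nu)d^{nk}$ inverse branches, with images of diameter tending uniformly to $0$ as $k\to\infty$. We call them \textit{small branches}.
\end{itemize}

Choose a repelling periodic point $x\in J\cap U_{1/2}$, and replace $f$ by an iterate fixing it. Let $Q$ be the set of smooth points at which some $f^{k}$ is \'etale with value $x$. Then
\begin{equation}\label{dense}
J\subset\overline{Q}.
\end{equation}
Indeed, by (b) and (c), if a ball $B_{a}$ associated with $\nu$ meets $Q$, then $\mu(\overline Q)\geq1-\nu$. Taking $a=x$ gives $\mu(\overline Q)>0$. So $\overline Q$ meets every $U_{\nu}$, and $\mu(\overline Q)=1$.

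\paragraph{The Poincar\'e map.} Let $\lambda_{1},\dots,\lambda_{n}$ be the multipliers at $x$, and $\chi_{j}=\log|\lambda_{j}|>0$. Give the coordinate $z_{j}$ of $\CC^{n}$ the weight $\chi_{j}$, and $\partial/\partial z_{j}$ the weight $-\chi_{j}$. The Poincar\'e--Dulac theorem provides a holomorphic map $\phi:\CC^{n}\to V$, invertible near $0$, and a weight-preserving polynomial automorphism $A$ such that
\[\phi(0)=x,\qquad f\phi=\phi A.\]
Here $A$ is the commuting product of $\mathrm{diag}(e^{\chi_{j}})$ and an automorphism whose positive and negative iterates have polynomially growing coefficients. On the finite-dimensional space $\mathfrak{v}_{b}$ of vector fields of weight $b$, all eigenvalues of $A_{*}$ have modulus $e^{-b}$. The possible weights form a discrete set that is bounded below.

Fix a small ball $B$ centered at $0$, and identify it with $\phi(B)\subset\Vreg$. Passing to an iterate, we assume $A^{-1}B\Subset B$. Put $\tilde T=\phi^{*}T$, so that $A^{*}\tilde T=\tilde T\circ f^{*}$. Lemma \ref{normal}, applied to the maps $\phi\gamma$, shows:
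\begin{equation}\label{jets}
\begin{gathered}
\text{the holomorphic automorphisms $\gamma$ of $\CC^{n}$ fixing $0$ and $\tilde T$}\\
\text{have uniformly bounded jets of each order at $0$.}
\end{gathered}
\end{equation}

The polynomial automorphisms preserving the filtration of $\CC[z_{1},\dots,z_{n}]$ by weighted degree form a linear algebraic group, with Lie algebra $\bigoplus_{b\leq0}\mathfrak{v}_{b}$. Let $H$ be its closed subgroup preserving $\tilde T$. It is a real Lie group normalized by $A$. Let $\fh$ be its Lie algebra and $H_{0}\subset H$ the stabilizer of $0$. By (\ref{jets}), $H_{0}$ is compact. It therefore embeds in $\mathrm{U}(n)$ through the derivative at $0$, and
\[\dim_{\R}\fh\leq n^{2}+2n.\]

A \textit{Killing field} is a local holomorphic vector field whose real flow preserves every $T_{\alpha}$ (or every $\tilde T_{\alpha}$, on $\CC^{n}$). The germs of Killing fields at a smooth point $z$ form a real Lie algebra $\cK_{z}$. The Killing condition is closed under locally uniform limits. It is preserved by every local isomorphism that pulls $T$ back to some $T\circ M$.

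\begin{proposition}\label{killing}
We have $\cK_{0}=\fh$. Consequently, $\dim\cK_{z}\leq\dim\fh$ for all $z\in J\cap\Vreg$.
\end{proposition}

\begin{proof}
The second claim follows from the first and (\ref{dense}), since $\cK_{z}\cong\cK_{0}$ for $z\in Q$.

Put $\fg_{b}=\mathfrak{v}_{b}\cap\cK_{0}$. This space is finite-dimensional and $A_{*}$-invariant, so its elements are Killing on all of $\CC^{n}$. Set $\fg=\bigoplus_{b}\fg_{b}$, $\fn=\bigoplus_{b<0}\fg_{b}$ and $\fn_{\CC}=\fn+i\fn$. Note that $\fh=\fn\oplus\fg_{0}$, and that $\fn_{\CC}$ is the Lie algebra of a unipotent group of polynomial automorphisms.

\paragraph{Step 1.} We show that the homogeneous components of any $\xi\in\cK_{0}$ lie in $\fg$.

Let $\xi_{b}$ be the component of lowest weight. For large $k$, the field $e^{kb}A^{k}_{*}\xi$ is Killing on $B$, and it differs there from $e^{kb}A^{k}_{*}\xi_{b}$ by $o(1)$. Killing fields form a closed subspace of the bounded holomorphic fields on $B$. So $e^{kb}A^{k}_{*}\xi_{b}$ tends to $0$ in $\mathfrak{v}_{b}/\fg_{b}$. The eigenvalues of $e^{b}A_{*}$ on this quotient have modulus $1$, which forces $\xi_{b}\in\fg_{b}$. We then repeat the argument with $\xi-\xi_{b}$.

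It remains to prove that $\fg$ has no positive weight.

\paragraph{Step 2.} We show that the space of values $\fn_{\CC}(z)$ has constant dimension, and that
\begin{equation}\label{tangent}
\xi(z)\in\fn_{\CC}(z)\quad\text{for all }\xi\in\fg,\ z\in\CC^{n}.
\end{equation}

Let $s=\dim_{\CC}\fn_{\CC}(0)$. We have $\dim\fn_{\CC}(z)\geq s$ near $0$, hence everywhere by $A$-invariance. By Step 1, the values of $\cK_{0}$ at $0$ span $\fn_{\CC}(0)$. So at every point of $Q\cap B$, the values of $\fg$ span a complex space of dimension at most $s$. By (\ref{dense}), $Q\cap B$ lies in no proper analytic subset of $B$. The bound therefore holds on all of $\CC^{n}$, which proves both claims.

\paragraph{Step 3.} Suppose that $\fg$ has a least positive weight $a$, and let $0\neq\xi\in\fg_{a}$. We show that $[\xi,\fn]\subset\fn$. The computation is a variant of the vanishing of prolongations of orthogonal Lie algebras; compare \cite{Mor08}.

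Since $\fg_{0}$ generates a subgroup of the compact group $H_{0}$, it acts by skew-symmetric operators for suitable inner products on the spaces $\fg_{b}$. Put $X=[\xi,\cdot]$ and $W_{b}=\bigoplus_{j\geq0}\fg_{b-ja}$. If $Y'$ is an operator on $\fg$ lowering weights by $a$, then $\tr(XY'|\fg_{b})=\tr(Y'X|\fg_{b-a})$. Summing gives
\begin{equation}\label{trace}
\tr([X,Y']\,|\,W_{b})=-\tr(Y'X\,|\,\fg_{b}).
\end{equation}
Let $\eta\in\fg_{-a}$, $Y=[\eta,\cdot]$ and $C=[X,Y]$. As $C$ is skew-symmetric, (\ref{trace}) shows that $YX$, and hence $XY$, has trace zero on every $\fg_{b}$. The same argument, with $[\xi,[\xi,\eta]]\in\fg_{a}$ in place of $\xi$, applies to $[X,C]Y$. Now take $Y'=CY$ in (\ref{trace}). Since $[X,CY]=[X,C]Y+C^{2}$, we get, for the Hilbert--Schmidt norm,
\begin{equation}\label{hs}
\|C|_{W_{b}}\|^{2}=\tr(CYX\,|\,\fg_{b}).
\end{equation}

If $-a<b<0$, then $X$ vanishes on $\fg_{b}$ by the minimality of $a$, so $C=0$ on $W_{b}$. For $b=-a$, let $(e_{i})$ be an orthonormal basis of $\fg_{-a}$, and let $Y_{i},C_{i}$ correspond to $\eta=e_{i}$. Then $Y_{i}Xe_{j}=-C_{j}e_{i}$, and (\ref{hs}) gives
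\[\sum_{i,j}\|C_{i}e_{j}\|^{2}\leq\sum_{i}\|C_{i}|_{W_{-a}}\|^{2}=\sum_{i,j}\langle C_{j}e_{i},C_{i}e_{j}\rangle.\]
This forces $C_{i}e_{j}=C_{j}e_{i}$. The quantity $\langle C_{i}e_{j},e_{k}\rangle$ is thus symmetric in $i,j$ and skew-symmetric in $j,k$, so it is zero. The displayed equality then gives $C_{i}=0$ on $W_{-a}$.

The spaces $W_{b}$ with $-a\leq b<0$ span $\fn$. So $\kappa=[\xi,\eta]\in\fg_{0}$ commutes with $\fn_{\CC}$. Given $z$, use (\ref{tangent}) to choose $\eta'\in\fn_{\CC}$ with $\eta'(z)=\kappa(z)$. The two fields commute, so their trajectories through $z$ coincide. That of $\kappa$ is bounded in real time, and that of $\eta'$ is polynomial. Hence they are constant, and $\kappa=0$. We have shown $[\xi,\fg_{-a}]=0$. With the minimality of $a$, this gives $[\xi,\fn]\subset\fn$.

\paragraph{Step 4.} We show that $\xi$ is complete, and reach a contradiction.

By Step 2, the orbits of $\exp\fn_{\CC}$ are the leaves of a foliation to which $\xi$ is tangent. Let $\eta\in\fn_{\CC}$ and $\eta_{t}=e^{-tX}\eta\in\fn_{\CC}$. On $\R\times\CC^{n}$, the complete field $\eta_{t}$ commutes with $\partial_{t}+\xi$. So if $c(t)$ is a trajectory of $\xi$, then $\exp(\eta_{t})c(t)$ is another one. The interval of existence of the trajectory of $\xi$ is therefore the same for all starting points of a leaf. Since trajectories stay in their leaf, this interval is $\R$.

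The flow of $\xi$ fixes $0$ and $\tilde T$. Its jets at $0$ are polynomial in $t$, because $\xi$ has positive weight. By (\ref{jets}) they are constant, so $\xi=0$, a contradiction.
\end{proof}

We now pass from vector fields to maps.

\begin{lemma}\label{rigid}
Let $z\in Q\cap B$. Let $\gamma_{i}$ be holomorphic maps from a fixed ball around $z$ to $\CC^{n}$ that preserve $\tilde T$ and converge uniformly to the identity. Then $\gamma_{i}\in H$ for large $i$, and $\gamma_{i}\to\id$ in $H$.
\end{lemma}

\begin{proof}
Since $\cK_{z}=\fh$, the conclusion says that $\gamma_{i}=\exp\xi_{i}$ near $z$, with $\xi_{i}\to0$ in $\cK_{z}$. Transporting this statement by an iterate of $f$, we may assume $z=0$. Conjugating by a power of $A$, we may assume that the ball is $B$.

For $\gamma:B\to\CC^{n}$ preserving $\tilde T$, put $e(\gamma)=\inf_{h\in H}\sup_{B}|h\gamma-\id|$. We claim that
\begin{equation}\label{super}
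e(A\gamma A^{-1})=o(e(\gamma))\quad\text{as }e(\gamma)\to0.
\end{equation}
If $e(\gamma)=0$, both sides vanish. Otherwise, consider a sequence $\beta_{j}$ with $0<e(\beta_{j})\to0$. Composing with elements of $H$, we assume $\varepsilon_{j}:=\sup_{B}|\beta_{j}-\id|\leq2e(\beta_{j})$. Along a subsequence, $(\beta_{j}-\id)/\varepsilon_{j}$ converges locally uniformly to a field $\xi$. Dividing $\beta_{j}^{*}\tilde T-\tilde T=0$ by $\varepsilon_{j}$ and testing against smooth forms, we see that $\xi$ is Killing. So $\xi\in\fh$ by Proposition \ref{killing}. Then $\exp(-\varepsilon_{j}\xi)\beta_{j}=\id+o(\varepsilon_{j})$ on $A^{-1}B$, and conjugating by $A$ proves (\ref{super}).

If $e(\gamma)$ is small enough, it follows that $e(A^{k}\gamma A^{-k})$ decays faster than any geometric sequence. Conjugating back, we find $h_{k}\in H$ such that $\sup_{A^{-k}B}|h_{k}\gamma-\id|$ has the same property. The set $A^{-k}B$ contains a ball of radius $e^{-O(k)}$ around $0$. By Cauchy's estimates, every jet of $h_{k}\gamma$ at $0$ tends to that of the identity. The $h_{k}$ have bounded degree, so they converge to a polynomial map $h$ with $h\gamma=\id$. Pullback by $h$ is injective and preserves each finite-dimensional step of the weight filtration, so $h$ is an automorphism. Thus $h\in H$, and $\gamma\in H$.

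This applies to $\gamma_{i}$ for large $i$. The convergence in $H$ follows from the bound on degrees.
\end{proof}

\section{A linear representation of the semigroup}\label{sec-mon}

We continue $\fh$ analytically over a Zariski open set. This needs an argument, because there may be many more Killing fields away from $J$. We use a length--area estimate of the kind found in \cite{BD01}.

Call a smooth path in $\Vreg$ \textit{good} if every $f^{k}$ is an unramified covering over it, its endpoints satisfy (b), and the mean length of its $d^{nk}$ lifts by $f^{k}$ is $O(d^{-k/3})$.

\begin{lemma}\label{paths}
Any finite family of smooth paths in $\Vreg$ can be made good by a diffeomorphism arbitrarily close to the identity.
\end{lemma}

\begin{proof}
Let $\sigma_{k}(p)$ be the mean of $\|Dg(p)\|$ over the $d^{nk}$ local inverse branches $g$ of $f^{k}$. By the Cauchy--Schwarz inequality,
\[\int\sigma_{k}^{2}\,\omega^{n}\leq nd^{-nk}\int\omega\wedge((f^{k})^{*}\omega)^{n-1}=O(d^{-k}).\]
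So $\sigma=\sum_{k}d^{k/3}\sigma_{k}$ is integrable. By composing finitely many flows, we get a family of diffeomorphisms $\tau_{t}$, with $t$ in a small Euclidean ball and $\tau_{0}=\id$, such that $t\mapsto\tau_{t}(p)$ is a submersion for each $p$ on the paths. By Fubini's theorem, for almost every $t$ the function $\sigma$ is integrable along the moved paths. For almost every $t$ these paths also avoid any given countable union of proper subvarieties, as these have real codimension at least $2$.
\end{proof}

\begin{proposition}\label{locsys}
There are a dense Zariski open set $U\subset\Vreg$ and a local system $\cH$ of Killing fields on $U$ of rank $\dim\fh$. Its monodromy group $\Lambda$ is virtually nilpotent.
\end{proposition}

\begin{proof}
Let $B'\Subset B$ be a smaller ball centered at $0$. Put $\nu=\mu(B')/4>0$ and $U=U_{\nu}$.

\paragraph{Step 1.} We construct $\cH$. For $a\in U$, let $I_{k}(a)$ be the set of small branches of $f^{k}$ on $B_{a}$ whose image meets $B'$. By (b) and (c), it has at least $(3\nu-o(1))d^{nk}$ elements. For large $k$ their images lie in $B$, so each $g\in I_{k}(a)$ gives a space $g^{*}\fh$ of Killing fields on $B_{a}$. We claim that all but $o(d^{nk})$ of these are equal to one space $\cH(B_{a})$, independent of $k$.

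Let $0<\nu'<\nu$. Choose $a'\in J\cap U_{\nu'}$, with the ball $B_{a'}$ associated with $\nu'$, and a good path $\ell$ from $B_{a}$ to $B_{a'}$. For all but $(\nu'+o(1))d^{nk}$ elements $g\in I_{k}(a)$, the lift of $\ell$ determined by $g$ has length at most $d^{-k/4}$ and ends on a small branch $g'$ over $B_{a'}$. For large $k$, this lift and the image of $g'$ lie in $B$. So $g^{*}\fh$ continues along $\ell$ to $g'^{*}\fh$. By Proposition \ref{killing}, $g'^{*}\fh$ is the space of all Killing fields on $B_{a'}$. Hence $g^{*}\fh$ is the same for all these $g$ and $k$. Since $3\nu>2\nu'$, different choices of $\nu',a',\ell$ give the same space. Letting $\nu'\to0$ proves the claim.

At a very general point of $B_{a}\cap B_{b}$, at least $(2\nu-o(1))d^{nk}$ branches belong to both $I_{k}(a)$ and $I_{k}(b)$. The spaces $\cH(B_{a})$ therefore agree on overlaps, and define $\cH$.

We record a uniqueness property. By Proposition \ref{killing}, two local systems of Killing fields of rank $\dim\fh$ on a connected open set meeting $J$ agree at a point, hence everywhere. Removing a proper analytic subset leaves such a set connected and meeting $J$. In particular, $\cH=\fh$ on $B\cap U$. Likewise, $(f^{k})^{*}\cH=\fh$ on the part of $B\cap f^{-k}(U)$ where $f^{k}$ is \'etale.

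\paragraph{Step 2.} We bound the growth of $\Lambda$, as one does for the fundamental group of a manifold with an expanding map \cite{Gro81}. By Lemma \ref{paths}, there are finitely many good loops generating $\pi_{1}(U,p)$, for some $p$. Each loop permutes $f^{-k}(p)$. So the lifts of a product of at most $m$ of these loops and their inverses have mean length $O(md^{-k/3})$.

At least $(4\nu-o(1))d^{nk}$ lifts start in $B'$. We can therefore choose $k$ with $d^{k}=O(m^{3})$ such that every such product has a lift contained in $B$. Along this lift, $(f^{k})^{*}\cH$ is the constant system $\fh$. The monodromy of the product is thus determined by the two endpoints of the lift, and takes at most $d^{2nk}=O(m^{6n})$ values. So $\Lambda$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gro81}.
\end{proof}

We say that $h\in H_{0}$ \textit{comes from $S$} if, on some non-empty open subset of $B\cap h^{-1}B$, it is a composition of elements of $S$ and of local inverses of elements of $S$.

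\begin{proposition}\label{solv}
Suppose that $S$ fixes $T$ and that $\Delta(F)>c_{2}((n^{2}+2n)^{2})$. Then the elements of $H_{0}$ that come from $S$ generate a virtually solvable group.
\end{proposition}

\begin{proof}
Fix $p\in B\cap U$, so that $\cH_{p}=\fh$ and $\Lambda\subset\GL(\fh)$. For $w\in S$, let $U_{w}$ be the part of $U\cap w^{-1}(U)$ where $w$ is \'etale. By the uniqueness property, $w^{*}\cH=\cH$ on $U_{w}$. Let $\Theta(w)\subset\GL(\fh)$ be the set of all compositions
\[\cH_{p}\longrightarrow\cH_{u}\xrightarrow{\;w_{*}\;}\cH_{w(u)}\longrightarrow\cH_{p},\qquad u\in U_{w},\]
where the outer arrows are continuations along paths in $U$.

A path in $U$ with endpoints in $U_{w}$ can be deformed into $U_{w}$, and $w_{*}$ commutes with continuation along such a path. Hence $\Theta(w)$ is a single coset $\Lambda\theta$, it contains $\theta\Lambda$, and $\Theta(ww')=\Theta(w)\Theta(w')$. The inclusion $\theta\Lambda\theta^{-1}\subset\Lambda$ shows that $\theta$ normalizes the Zariski closure $\bar\Lambda$ of $\Lambda$ in $\GL(\fh\otimes_{\R}\CC)$. Let $\MM$ be the Zariski closure of the group generated by $\Lambda$ and all the $\Theta(w)$. We obtain a homomorphism
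\[S\longrightarrow\MM/\bar\Lambda\]
with Zariski dense image.

The adjoint representation of $\MM/\bar\Lambda$ has dimension at most $(n^{2}+2n)^{2}$. By Theorem \ref{linear}(ii), its image is virtually solvable. So $\MM/\bar\Lambda$ is virtually solvable, and so is $\MM$ by Proposition \ref{locsys}.

If $h$ comes from $S$, follow a general point through the composition that defines it. Since $\cH$ is constant on $B\cap U$, we find that $h_{*}\in\GL(\fh)$ belongs to $\MM$. Finally, the kernel of $H_{0}\to\GL(\fh)$ centralizes the identity component of the compact Lie group $H_{0}$, so it is virtually abelian.
\end{proof}

\section{Proof of the Theorems}

\begin{proof}[Proof of Theorem \ref{preper}]
The field $\K$ is not algebraic over a finite field, since all points would then be preperiodic. Choose $K$ so that $V(K)$ contains a point that is preperiodic for exactly one of $f$ and $g$. By Lemma \ref{fixed}, $f$ and $g$ fix different systems of heights. As $F$ must contain a polarized element, Proposition \ref{common} gives $\Delta(F)\leq c(r)$. The metrics attached to different polarizations are equivalent, so for large $j,k$ the maps $f^{j}$ and $g^{k}$ contract one of them with ratio $1/2$. Proposition \ref{contr} gives the last claim.
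\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $C(n,r)=\max(c(r),c_{2}((n^{2}+2n)^{2}))$ and suppose $\Delta(F)>C(n,r)$. We must show that $S=\langle F\rangle$ has polynomial growth. By the Lefschetz principle we may take $\K=\CC$.

By Proposition \ref{common}, $G$ is virtually nilpotent, and $S$ fixes a system of heights and a system of currents $T$. Choose a polarized $f\in S$, and use the notation of Section \ref{sec-sym}. We take $K$ large enough that $x\in V(K)$. By Lemma \ref{fixed}, the orbit $O=Sx$ is finite. As in \cite[\S4]{BHPT24}, we count elements of $S$ through their germs along this orbit. Some care is needed, as $O$ may contain critical or singular points.

\paragraph{Step 1.} We show that the local degrees at $x$ of the elements of $S$ are bounded.

First, a holomorphic germ $\psi:(\CC^{n},0)\to V$ with $\psi^{*}T=\tilde T\circ M$ and $M\in\GL(N)$ is finite. Otherwise $\psi$ is constant along a non-constant holomorphic disc $c$ with $c(0)=0$, and $c^{*}\tilde T=0$. The maps $f^{k}\phi c$ then form a normal family by Lemma \ref{normal}. This is impossible: since $x$ is repelling, their first non-zero Taylor coefficient is unbounded.

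For $g\in F$, the isometry $\bar g^{-1}$ is a limit of positive powers of $\bar g$. So the closure of $\{\bar w\;|\;w\in S\}$ in $\GL(N)$ is a group. Given $w\in S$, we can thus choose $u\in S$ with $\overline{uw}$ in a fixed compact neighborhood of the identity. Choose $k$ with $d^{k}\leq d_{uw}<d^{k+1}$. The map $\psi=uw\phi A^{-k}$ satisfies $\psi(0)\in O$ and $\psi^{*}T=\tilde T\circ M$, where $M=(f^{*})^{-k}(uw)^{*}$ stays in a compact subset of $\GL(N)$.

By Lemma \ref{normal} these maps form a normal family, and all their limits are finite at $0$. Compose them with a fixed finite projection to $(\CC^{n},0)$ at each point of $O$. By Rouch\'e's theorem, the local degree at $0$ of such compositions is upper semicontinuous, hence bounded. It is at least the local degree of $w$ at $x$.

\paragraph{Step 2.} We reduce the problem to a group of germs.

Let $w_{0}\in S$ have maximal local degree at $x$. Choose a multiple $e$ of $[\GG:\GG^{\circ}]$ such that $f^{e}$ is idempotent on $O$. Replace $w_{0},f,A$ by $f^{e}w_{0}^{e},f^{e},A^{e}$. Then $w_{0}$ still has maximal local degree, and $f$ fixes $y=w_{0}(x)$. Moreover $f^{*}$ commutes with $w_{0}^{*}$, because semisimple elements of the connected nilpotent group $\GG^{\circ}$ are central.

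By maximality, every element of $S$ has local degree $1$ at $y$. As $V$ is normal, it is a local isomorphism there. For $w\in S\cup\{\id\}$, let $[w]$ be the pair formed by the germ of $w$ at $y$ and the matrix $(w^{*})^{-1}$. For each $y'\in Sy$ choose $u_{y'}\in S\cup\{\id\}$ sending $y$ to $y'$, with $u_{y}=\id$. Let $\Gamma\subset\mathrm{Aut}(V,y)\times G$ be the group generated by the finitely many pairs
\[[u_{g(y')}]^{-1}[gu_{y'}],\qquad g\in F,\ y'\in Sy,\]
where $\mathrm{Aut}(V,y)$ is the group of automorphisms of the analytic germ.

By induction, a word $w$ of length $m$ satisfies $[w]=[u_{w(y)}]\gamma$, with $\gamma$ a product of $m$ generators of $\Gamma$. An endomorphism is determined by its germ. By Wolf's theorem \cite{Wol68}, it suffices to prove that $\Gamma$ is virtually nilpotent. Let $\Gamma_{1}$ be the kernel of $\Gamma\to G$. It is a group of germs preserving $T$.

\paragraph{Step 3.} Put $\psi_{0}=w_{0}\phi$. Let $\Psi$ be the set of germs $\psi:(\CC^{n},0)\to(V,y)$ with $\psi^{*}T=\psi_{0}^{*}T$. The group $H_{0}$ acts on it on the right. We show that $\Psi/H_{0}$ is finite.

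Consider $\psi_{i}\in\Psi$ that are defined, and satisfy $\psi_{i}^{*}T=\psi_{0}^{*}T$, on balls exhausting $\CC^{n}$. By Lemma \ref{normal}, a subsequence converges to an element $\psi\in\Psi$ that is \textit{entire}, meaning that it has these properties on all of $\CC^{n}$. Since $\psi$ is finite at $0$, it is a local isomorphism at some $z\in Q\cap B$, by (\ref{dense}). Applying Lemma \ref{rigid} to $\psi^{-1}\psi_{i}$ near $z$, we get $\psi_{i}=\psi h_{i}$ with $h_{i}\to\id$ in $H$. This identity extends to $0$ by analytic continuation. As $0$ is isolated in $\psi^{-1}(y)$, we have $h_{i}\in H_{0}$ for large $i$. Thus infinitely many $\psi_{i}$ lie in a single orbit of entire elements.

In particular, the entire elements form finitely many orbits. Since $f$ is invertible at $y$ and $f^{*}$ commutes with $w_{0}^{*}$, the map $\mathcal{R}:\psi\mapsto f\psi A^{-1}$ is a bijection of $\Psi$, and of $\Psi/H_{0}$. It sends entire elements to entire elements, so it permutes their finitely many orbits. For any $\psi\in\Psi$, the previous paragraph applies to the sequence $\mathcal{R}^{k}\psi$. So some $\mathcal{R}^{k}\psi$ is entire, and hence so is $\psi$.

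\paragraph{Step 4.} We show that $\Gamma$ is virtually nilpotent.

Let $H'$ be the group of $h\in H_{0}$ such that $\psi_{0}h=\gamma\psi_{0}$ for some $\gamma\in\Gamma_{1}$. The germ $\psi_{0}$ is finite and surjective, so $h\mapsto\gamma$ is a well-defined homomorphism. Its image is the stabilizer of $\psi_{0}H_{0}$ for the left action of $\Gamma_{1}$ on $\Psi/H_{0}$, and has finite index by Step 3. Near a general point close to $0$ we have $h=w_{0}^{-1}\gamma w_{0}$, so $h$ comes from $S$. By Proposition \ref{solv}, $H'$ is virtually solvable, and therefore so is $\Gamma_{1}$.

The map $\psi_{0}$ gives a finite extension of local rings $\cO_{y}\subset\cO_{0}$. By the Artin--Rees lemma, each $\cO_{y}/\fm_{y}^{l}$ is an $H'$-equivariant subquotient of some $\cO_{0}/\fm_{0}^{l'}$. Since $H_{0}$ is compact, its elements act semisimply on the latter. Every element of $\Gamma_{1}$ has a power in the image of $H'$, so it acts semisimply on each $\cO_{y}/\fm_{y}^{l}$. If it acts trivially on the Zariski tangent space $T_{y}V$, it is also unipotent on these quotients, and is the identity.

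Thus $\Gamma$ embeds in $\GL(T_{y}V)\times\GL(N)$, and $\Gamma_{1}$ is a virtually solvable group of semisimple elements. By the Lie--Kolchin theorem, the identity component of its Zariski closure is a torus $\mathbb{T}$. This torus is normalized by $\Gamma$, hence centralized by a subgroup of finite index. The finitely generated group $\Gamma/(\Gamma_{1}\cap\mathbb{T})$ maps to $G$ with finite kernel, so it is virtually nilpotent. It follows that $\Gamma$ is virtually nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Every element of $S$ is semi-polarized by $\cO(1)$. If $S\not\subset\mathrm{PGL}_{n+1}$, every finite generating set contains a polarized element, and Theorem \ref{main} applies with $r=1$. Otherwise $S\subset\mathrm{PGL}_{n+1}(K)$ for a finitely generated field $K$. The group it generates is not virtually nilpotent, by \cite{Wol68}. Theorem \ref{linear}(i), applied in the adjoint representation, bounds $\Delta(S)$.
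\end{proof}

\begin{remark}\label{rem1}
One cannot take $c(2)=1$ in Theorem \ref{preper}, so the common polarization cannot simply be dropped from \cite[Theorem 1.1]{Bea25}. On $\Ps^{1}_{\CC}\times\Ps^{1}_{\CC}$, the maps
\[f(s,t)=(t,s^{4}),\qquad g(s,t)=(t^{4}+1,s)\]
are polarized by $\cO(2,1)$ and $\cO(1,2)$ respectively. The point $(0,0)$ is fixed by $f$ and has an infinite orbit under $g$. But $fg$ changes only the second coordinate and $gf$ only the first, so $fg^{2}f=gf^{2}g$.
\end{remark}

\begin{remark}\label{rem2}
The constants $C(n,1)$ cannot be bounded independently of $n$. The following construction is in the spirit of \cite{GH01}. Let $E$ be an elliptic curve, and let the integral quaternions act on $W=E^{4}$ by their regular representation. The endomorphisms $a=(1+2i)^{2}$, $b=(1+2j)^{2}$ and $c=5$ multiply the product polarization by $25$. The first two are independent, as recalled in \cite[\S3]{BHPT24}.

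Let $\Omega$ be an infinite, finitely generated, residually finite torsion group, such as Grigorchuk's group. Given $l$, choose $e$ such that all elements of length at most $l$ in $\Omega$ have order dividing $e$. Choose a finite quotient $\Omega'$ with two elements $q_{1},q_{2}$ at distance greater than $2el$. On $V=W^{\Omega'}$, let $F$ consist of the generators of $\Omega$, permuting the factors, and of the map $f$ acting by $a$ on the factor $q_{1}$, by $b$ on the factor $q_{2}$, and by $c$ on the others. Then $r(F)=1$.

The semigroup $\langle F\rangle$ contains a conjugate of $f$ acting by $b$ on the factor $q_{1}$, so it has exponential growth. Now let $u,v$ be words of length at most $l$. Then $u^{e}$ and $v^{e}$ preserve each factor. On a given factor, both are words in $a,c$ or both are words in $b,c$. So they commute, and $\Delta(F)>l$.
\end{remark}

\begin{remark}
We do not know whether $C(n,r)$ can be chosen independently of $r$. Our argument does not treat generators that are surjective but not semi-polarized, and in positive characteristic it gives only Theorem \ref{preper}.
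\end{remark}

\begin{thebibliography}{BHPT24}

\bibitem[BD01]{BD01}
J.-Y. Briend and J.~Duval, \emph{Deux caract\'erisations de la mesure d'\'equilibre d'un endomorphisme de $\Ps^{k}(\CC)$}, Publ. Math. IH\'ES \textbf{93} (2001), 145--159.

\bibitem[Bea25]{Bea25}
A.~Beaumont, \emph{A uniform Tits alternative for endomorphisms of the projective line}, 2025, arXiv:2504.14263.

\bibitem[BG05]{BG05}
E.~Breuillard and T.~Gelander, \emph{Cheeger constant and algebraic entropy of linear groups}, Int. Math. Res. Not. (2005), no.~56, 3511--3523.

\bibitem[BHPT24]{BHPT24}
J.~P. Bell, K.~Huang, W.~Peng, and T.~J. Tucker, \emph{A Tits alternative for endomorphisms of the projective line}, J. Eur. Math. Soc. \textbf{26} (2024), 4903--4922.

\bibitem[Bre11]{Bre11}
E.~Breuillard, \emph{A height gap theorem for finite subsets of $\GL_{d}(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. \textbf{174} (2011), 1057--1110. Numbering as in arXiv:0804.1391.

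\bibitem[DNT15]{DNT15}
T.-C. Dinh, V.-A. Nguy\^en, and T.~T. Truong, \emph{Equidistribution for meromorphic maps with dominant topological degree}, Indiana Univ. Math. J. \textbf{64} (2015), 1805--1828. Numbering as in arXiv:1303.5992.

\bibitem[DS02]{DS02}
T.-C. Dinh and N.~Sibony, \emph{Sur les endomorphismes holomorphes permutables de $\Ps^{k}$}, Math. Ann. \textbf{324} (2002), 33--70.

\bibitem[Gel08]{Gel08}
T.~Gelander, \emph{Notes on uniform exponential growth and Tits alternative}, 2008, arXiv:0803.3383.

\bibitem[GH01]{GH01}
R.~Grigorchuk and P.~de~la Harpe, \emph{Limit behaviour of exponential growth rates for finitely generated groups}, Monogr. Enseign. Math. \textbf{38} (2001), 351--370.

\bibitem[Gro81]{Gro81}
M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981), 53--78.

\bibitem[Gue05]{Gue05}
V.~Guedj, \emph{Ergodic properties of rational mappings with large topological degree}, Ann. of Math. \textbf{161} (2005), 1589--1607.

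\bibitem[KS16]{KS16}
S.~Kawaguchi and J.~H. Silverman, \emph{On the dynamical and arithmetic degrees of rational self-maps of algebraic varieties}, J. Reine Angew. Math. \textbf{713} (2016), 21--48.

\bibitem[Lev90]{Lev90}
G.~M. Levin, \emph{Symmetries on Julia sets}, Mat. Zametki \textbf{48} (1990), no.~5, 72--79.

\bibitem[Mor00]{Mor00}
A.~Moriwaki, \emph{Arithmetic height functions over finitely generated fields}, Invent. Math. \textbf{140} (2000), 101--142.

\bibitem[Mor08]{Mor08}
T.~Morimoto, \emph{Cartan connection associated with a subriemannian structure}, Differential Geom. Appl. \textbf{26} (2008), 75--78.

\bibitem[Ued98]{Ued98}
T.~Ueda, \emph{Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. \textbf{8} (1998), 319--334.

\bibitem[Wol68]{Wol68}
J.~A. Wolf, \emph{Growth of finitely generated solvable groups and curvature of Riemannian manifolds}, J. Differential Geom. \textbf{2} (1968), 421--446.

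\bibitem[Zha26]{Zha26}
Y.~Zhang, \emph{Measure rigidity for regular polynomial endomorphisms and applications}, 2026, arXiv:2608.23749.

\end{thebibliography}

\end{document}
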